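\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\calclayout

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\tG}{{\widetilde G}}
\newcommand{\trho}{{\tilde\rho}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\Section}[1]{\bigskip\section{#1}\medskip}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Galois groups with few ramified primes]
{A Group of Order $2^n$ is a Galois Group with $n$ Ramified Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We prove that every group of order $2^n$ is the Galois group of
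a totally real, tamely ramified extension of~$\Q$ with exactly $n$
ramified primes, and that every countably based pro-$2$ group of
finite exponent is a Galois group over~$\Q$.
 This answers Serre's question whether the method of Scholz and
Reichardt can be adapted to the prime~$2$.
 For odd~$l$, we realize any nonabelian $l$-group with $d$ generators
and derived length~$\delta$ with at most $(3\delta-4)d$ ramified primes.
 In both proofs the primes are chosen one at a time, by Chebotarev's
theorem, so as to make a system of residue symbols triangular.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
\medskip

\setcounter{subsection}{-1}
\subsection{{}}
 Let $l$ be an odd prime.
 Scholz~\cite{Scholz} and Reichardt~\cite{Rei} realized every finite
$l$-group as a Galois group over~$\Q$ by solving central embedding
problems one after another.
 The solutions are kept in the class of \emph{Scholz extensions}:
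each ramified prime is congruent to~$1$ modulo a fixed large power
of~$l$, and its decomposition group equals its inertia group.
 One new prime at each step suffices to stay in this class.

 Serre~\cite[Section~2.1]{Ser} records two consequences of the method.
 A group of order $l^n$ can be realized with at most $n$ ramified
primes, and every countably based pro-$l$ group of finite exponent is
a Galois group over~$\Q$.
 He points out that the proof fails for $l=2$, and asks whether it can
be adapted to this case.

\subsection{{}}
 The obstacle is quadratic reciprocity.
 The new prime has to split in the field already constructed, and to
have prescribed Legendre symbols at the old primes.
 For $l=2$ these two demands can be incompatible.
 This is why Neukirch's generalization~\cite{Neu} requires the order of
the kernel to be prime to the number of roots of unity in the base
field; the recent application~\cite{MMRT} has a similar hypothesis.

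 Finite $2$-groups were realized by Shafarevich~\cite{Sha} (see
also~\cite[Section~IX.6]{NSW}), who at each step builds a much larger
extension and then passes to a suitable subfield.
 Schmid~\cite{Schmid} made this quantitative.
 His bound for the number of ramified primes is a polynomial in
the rank of the group, the polynomial depending on the $2$-class.
 Harpaz and Wittenberg~\cite{HW} gave a geometric proof of
the realization theorem.
 To our knowledge, neither of Serre's two statements has been
obtained for $l=2$.
 We prove both, by adding one prime at a time and never changing
the field already built.

\begin{thm1} \
\begin{enumerate}
\item Every group of order $2^n$ is the Galois group of a totally real
extension of\/ $\Q$ ramified at exactly $n$ primes.
 For any given $N$, one can arrange that these primes are congruent
to~$1$ modulo $2^N$ and that their decomposition groups coincide with
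their inertia groups.
\item Every countably based pro-$2$ group of finite exponent is
a Galois group over\/~$\Q$, and over any other number field.
\end{enumerate}
\end{thm1}

\subsection{{}}
 For an $l$-group $G$ with minimal number of generators $d$,
the \emph{minimal ramification conjecture} of Boston and
Markin~\cite{BM} predicts that $d$ ramified primes suffice.
 This is known for semiabelian groups~\cite{KS,KNS}.
 The best general bound for odd~$l$ that we know of is due to
Plans~\cite{Pl}.
 It is $d+\sum_{i=2}^{c-1}d_i$, where $c$ is the nilpotency class and
$d_i$ is the rank of the $i$-th lower central factor.
 This is at least~$c$, and can be exponential in~$c$.

\begin{thm2}
 Let $l$ be odd, and let $G$ be a finite $l$-group with $d$ generators
and derived length $\delta\ge2$.
 Then $G$ is the Galois group of a tamely ramified extension of\/ $\Q$
with at most $(3\delta-4)d$ ramified primes.
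\end{thm2}

 Since $\delta\le1+\log_2c$, the bound is less than $3d\log_2c$.
 Thus for odd~$l$ the conjectured value is correct up to a factor
$O(\log\log|G|)$.
 We do not prove the conjecture itself.

\subsection{{}}
 Our starting point for Theorem~2 is Positselski's proof that the Galois cohomology
of a number field is Koszul~\cite{Pos}.
 He uses Chebotarev's theorem to choose primes in a definite order, so
that each class in $H^2$ not yet accounted for is detected by one new
symbol.
 The leading terms of the cup product then form a graph without
triangles, or even a forest, and the reciprocity law is the only
relation between the local symbols.
 We use this way of choosing primes, rather than the Koszulity theorem
that it yields.

 For Theorem~1 a similar pattern appears one cohomological degree higher.
 A Scholz extension with group $G$ defines a linear function on
$H^3(G,\Z/2)$, whose vanishing removes the obstacle described above.
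 After a central extension by $\Z/2$, the new classes in $H^3$ have
leading terms of three kinds.
 Each kind is detected by its own symbol of the new prime, and
these symbols can be prescribed independently.
 So a single prime makes the function vanish again.
 For Theorem~2 the primes are arranged in at most $d$ chains, which
keeps the corank of their linking matrix bounded.

 The linear function is a version of Kim's arithmetic Chern--Simons
invariant~\cite{Kim}, written as a sum of local terms as
in~\cite{CKKPY}.
 Its use as an obstruction to embedding problems parallels the use of
the fundamental class by Sawin and Wood~\cite{SW}.
 Linking matrices are taken from Koch~\cite{Koch} and
Labute~\cite{Lab}.
 The pigeonhole argument with two primes in Section~4 is a known
device, see~\cite[Chapter~IX]{NSW} and~\cite{KLR}.

\subsection{{}}
 Section~1 describes the third cohomology of a central extension.
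 Section~2 contains the arithmetic background and the definition of
the invariant.
 Theorem~1 is proved in Section~3, and Theorem~2 in Section~4.

\Section{Preliminaries on Central Extensions}

\subsection{Cochains}
 All cochains are continuous, inhomogeneous and normalized (they vanish
when one of the arguments is~$1$).
 Unless another group of coefficients is named, they take values
in $\Z/2$, and characters are homomorphisms to $\Z/2$.
 The cup product is denoted by juxtaposition, and inflation is often
left implicit.
 Given a cochain $a$, we write $\hat a$ for its lifting to $\Z/4$ with
the values $0$ and~$1$, and $2a$ for the $\Z/4$-valued cochain $2\hat a$.
 For a character $\chi$ one has $d\hat\chi=2\chi\chi$.

\subsection{Liftings and twists}  \label{twists}
 Let $\tG\to G$ be a surjection of finite groups with the kernel
$Z=\{1,\zeta\}$.
 Fix a $1$-cochain $x$ on $\tG$ such that $x(\zeta g)=x(g)+1$.
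 Then $\omega=dx$ is inflated from a $2$-cocycle on~$G$.
 Define a $2$-cochain $y$ on $\tG$ and a $3$-cocycle $\beta$ on $G$ by
$$
 2y=d\hat x-\hat\omega,\qquad 2\beta=d\hat\omega.
$$
 Then $dy=\beta$.
 The restrictions of $x$ and $y$ to $Z$ are $t$ and $t^2$, where $t$ is
the nontrivial character of~$Z$.

 The liftings $r\colon H\to\tG$ of a homomorphism $\rho\colon H\to G$
correspond bijectively to the $1$-cochains $e$ with $de=\rho^*\omega$,
by the rule $e=r^*x$.
 Any two of them differ by a twist $r\mapsto r^\chi=r\zeta^\chi$ with
a character $\chi$ of~$H$.

\begin{lem}
 One has $(r^\chi)^*x=r^*x+\chi$.
 Let $X$ be a\/ $\Z/4$-valued cochain lifting~$\chi$, and define $w$ by
$(r^\chi)^*\hat x=r^*\hat x+X+2w$.
 Then $(r^\chi)^*y-r^*y$ is equal to $\chi\chi+dw$ if $X=\hat\chi$,
and to $dw$ if $X$ is a homomorphism.
\end{lem}

\begin{proof}
 The first formula is the defining property of~$x$.
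 Both liftings pull $\hat\omega$ back to the same cochain, so
$2((r^\chi)^*y-r^*y)=dX+2dw$.
\end{proof}

\subsection{Leading terms in degree three}  \label{leading}
 Let $P\subset H^1(G)\oplus H^2(G)$ be the subspace of all pairs
$(\psi,[\varepsilon])$ such that $[\psi\beta]=[\varepsilon\omega]$
in $H^4(G)$.
 For such a pair, choose a $3$-cochain $\theta$ on $G$ with
$d\theta=\psi\beta+\varepsilon\omega$.
 Then
\begin{equation}  \label{normal-form}
 \xi=\psi y+\varepsilon x+\theta
\end{equation}
is a $3$-cocycle on~$\tG$.
 Its restriction to $Z$ is the zero cochain.
 If $\varepsilon=d\alpha$, then $\varepsilon x=d(\alpha x)+\alpha\omega$.
 So the class of $\xi$ modulo the image of $H^3(G)$ depends only on
$(\psi,[\varepsilon])$, and does so linearly.

\begin{lem}
 Every class in $H^3(\tG)$ that restricts to zero on $Z$ is the sum of
a class of the form~\eqref{normal-form} and a class inflated from~$G$.
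\end{lem}

\begin{proof}
 Consider the Hochschild--Serre spectral sequence with
$E_2^{i,j}=H^i(G)\,t^j$.
 It is defined by a multiplicative filtration of the cochains~\cite{HS},
in which an inflated $i$-cochain has filtration~$i$.
 The equations $dx=\omega$ and $dy=\beta$ give $d_2t=[\omega]$, \
$d_2t^2=0$, and $d_3t^2=[\beta]$.

 Our class has filtration at least~$1$.
 Let $\psi t^2$ be its image in $E_\infty^{1,2}$.
 Then $d_3(\psi t^2)=[\psi\beta]$ vanishes in
$E_3^{4,0}=H^4(G)/H^2(G)[\omega]$.
 Hence there is a cocycle~\eqref{normal-form} with this~$\psi$, and its
leading term is $\psi t^2$.
 Subtracting it, we get a class of filtration at least~$2$.
 Its image in $E_\infty^{2,1}$ is represented by an element
$[\varepsilon]t$ with $[\varepsilon\omega]=0$.
 Subtracting the corresponding cocycle $\varepsilon x+\theta$, we get
a class of filtration~$3$, that is, an inflated one.
\end{proof}

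\Section{Preliminaries on Number Fields}

 Let $\Gamma_K$ denote the absolute Galois group of a number field~$K$,
and put $\Gamma=\Gamma_\Q$.
 For each place $v$ of $\Q$ choose a decomposition group
$\Gamma_v\subset\Gamma$.
 When $v$ is finite, $I_v$ is its inertia subgroup and $\Fr_v$ is
a Frobenius element.
 The word ``prime'' always refers to a finite place.

\subsection{Reciprocity}  \label{reciprocity}
 We use the following standard facts~\cite[Chapters~VII--VIII]{NSW}.
 The map $H^2(\Gamma)\to\bigoplus_vH^2(\Gamma_v)$ is injective, and
the invariants $\inv_v\in\Z/2$ of any global class add up to zero.
 The restriction $H^3(\Gamma)\to H^3(\Gamma_\infty)$ is an isomorphism.
 The quotient $\Gamma_v/I_v\simeq\widehat\Z$ has no cohomology in
degrees $\ge2$.

 Let $q$ be an odd prime and $\chi$, $\nu$ be characters of $\Gamma_q$,
with $\nu$ unramified.
 Then $\inv_q(\chi\nu)=\inv_q(\nu\chi)$ is equal to $\nu(\Fr_q)$ if
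$\chi$ is ramified, and to zero otherwise.

 For $q\equiv1\pmod4$, let $\chi_q$ be the character of $\Q(\sqrt q)$.
 One has $\chi_q(\Fr_u)=\chi_u(\Fr_q)$ for distinct such primes.
 A character of $\Gamma$ unramified at all primes outside a set $T$ of
such primes is a sum of characters $\chi_q$ with $q\in T$.

\subsection{Scholz data}  \label{scholz-data}
 Fix a power of two $m\ge4$.
 A \emph{framing} of a prime $q\equiv1\pmod{2m}$ is a homomorphism
$\lambda_q\colon\Gamma_q\to\Z/m$ that is surjective on~$I_q$.
 Since $\mu_{2m}\subset\Q_q$, Kummer theory shows that every framing
lifts to $\Z/2m$, and that every ramified character of $\Gamma_q$ is
the reduction of a framing.

 Let $G$ be a finite group of exponent dividing $m/2$.
 A \emph{Scholz datum} $(\rho,T)$ for $G$ consists of a surjection
$\rho\colon\Gamma\to G$ and a finite set $T$ of framed primes such that
\begin{itemize}
\item $\rho$ is trivial on $\Gamma_\infty$ and unramified outside~$T$;
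\item for each $q\in T$, the restriction of $\rho$ to $\Gamma_q$ factors
through~$\lambda_q$.
\end{itemize}
 The second condition implies that $\rho(\Gamma_q)=\rho(I_q)$.

 Put $C_v=\Z/m$ for $v\in T$, \ $C_v=\Gamma_v/I_v$ for the other primes,
and $C_\infty=1$.
 Then at every place the restriction of $\rho$ factors as
$\rho_v\lambda_v$, with a surjection $\lambda_v\colon\Gamma_v\to C_v$ and
a homomorphism $\rho_v\colon C_v\to G$.
 We have:
\begin{itemize}
\item[(i)] $\rho_v^*$ vanishes on $H^2(G)$ and $H^3(G)$;
\item[(ii)] $\lambda_v^*$ vanishes on $H^2(C_v)$.
\end{itemize}
 Both are clear for $v\notin T$.
 For $v\in T$, the map $\rho_v$ factors through the cyclic group of
order $m/2$.
 The second cohomology of this group dies on $\Z/m$, and its third
cohomology is spanned by a product of classes of degrees $1$ and~$2$.
 This gives~(i), and (ii) holds because $\lambda_v$ lifts to $\Z/2m$.

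\subsection{The invariant}  \label{invariant}
 Let $(\rho,T)$ be a Scholz datum and $\xi$ be a $3$-cocycle on~$G$.
 By~\ref{reciprocity} and~(i), there are $2$-cochains $h$ on $\Gamma$ and
$\eta_v$ on $C_v$ with $dh=\rho^*\xi$ and $d\eta_v=\rho_v^*\xi$.
 Set
$$
 z(\xi)=\sum_v\inv_v\bigl(h|_{\Gamma_v}-\lambda_v^*\eta_v\bigr)\in\Z/2.
$$
 Almost all the terms vanish, since $h$ factors through a finite
quotient of~$\Gamma$.
 The sum does not depend on the $\eta_v$ by~(ii), nor on $h$ by
reciprocity.
 For $\xi=d\alpha$ one can take $h=\rho^*\alpha$ and
$\eta_v=\rho_v^*\alpha$, which gives zero.
 So $z$ is a linear function on $H^3(G)$.
 It may depend on the framings.
 We call the datum \emph{unobstructed} if $z=0$.

\subsection{Unramified primitives}  \label{primitives}
 Keep the same datum, and let $L$ be the fixed field of $\ker\rho$.

\begin{lem}
 For every $2$-cocycle $\varepsilon$ on $G$ there is a $1$-cochain $e$
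on $\Gamma$ such that $de=\rho^*\varepsilon$ and $e|_{\Gamma_v}$ is
inflated from $C_v$ for all primes $v\notin T$.
 It is unique up to adding characters $\chi_q$ with $q\in T$.
 Its restriction to $\Gamma_L$ is a character, invariant under
conjugation by~$\Gamma$.
\end{lem}

\begin{proof}
 By~(i), the class of $\rho^*\varepsilon$ is trivial at all places, so it
has a primitive~$e$.
 At a prime $v\notin T$, this primitive differs from an inflated one by
a character $\nu_v$ of~$\Gamma_v$, and almost all $\nu_v$ are unramified.
 A suitable quadratic Dirichlet character agrees with $\nu_v$ on $I_v$
for all these~$v$; subtract it from~$e$.
 Uniqueness follows from~\ref{reciprocity}.
 Finally, $e(\gamma\gamma')=e(\gamma)+e(\gamma')$ whenever one of
the two factors lies in~$\Gamma_L$, because $\varepsilon$ is normalized.
 This implies the last assertion.
\end{proof}

\subsection{Characters with one ramified prime}  \label{one-prime}
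 In this subsection and the next, $l$ is odd and $m$ is a power of~$l$.
 Let $L/\Q$ and $M/L$ be finite Galois $l$-extensions unramified at~$l$.

\begin{lem}
 Let $\gamma\in\Gal(M/L)$, let $\Sigma$ be a finite set of primes of~$L$,
and let $c_w\in\Z/m$ be given for $w\in\Sigma$.
 There are infinitely many primes\/ $\fv\notin\Sigma$ of $L$ with
the following properties:
\begin{itemize}
\item the rational prime below\/ $\fv$ splits completely in $L(\mu_m)$;
\item the Frobenius of\/ $\fv$ in $M/L$ is conjugate to~$\gamma$;
\item there is a homomorphism $\chi\colon\Gamma_L\to\Z/m$, unramified
outside\/ $\fv$ and surjective on the inertia group at\/~$\fv$, such that
$\chi(\Fr_w)=c_w$ for all $w\in\Sigma$.
\end{itemize}
\end{lem}

\begin{proof}
 Enlarge $\Sigma$ so that it generates the class group, choosing the new
$c_w$ arbitrarily.
 Let $O$ be the group of $\Sigma$-units, and define $c\colon O\to\Z/m$ by
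$c(a)=\sum_wc_w\,w(a)$.
 Put $L'=L(\mu_m)$ and $N=L'(O^{1/m})$.

 By ramification at~$l$, one has
$\Gal(ML'/L)=\Gal(M/L)\times(\Z/m)^*$.
 The element $-1\in(\Z/m)^*$ shows that $H^1(\Gal(L'/L),\mu_m)=0$, so
$\Gal(N/L')=\Hom(O,\mu_m)$.
 The same element inverts $\Gal(N/L')$ and centralizes $\Gal(ML'/L')$.
 As $l$ is odd, $N\cap ML'=L'$.

 Identify $\mu_m$ with $\Z/m$.
 By Chebotarev's theorem, infinitely many primes $\fv$ of degree one
have a Frobenius element equal to $\gamma$ on~$M$, trivial on~$L'$, and
equal to $-c$ on~$N$.
 For such a prime, the $m$-th power residue symbol is a surjection $s$
from the local units at $\fv$ onto $\Z/m$ with $s|_O=-c$.
 So $s+\sum_wc_w\,w$ is a homomorphism on the $\Sigma$-id\`eles that
vanishes on~$O$.
 The quotient of the $\Sigma$-id\`eles by $O$ is the id\`ele class group,
and class field theory provides~$\chi$.
\end{proof}

\subsection{Linking matrices}  \label{linking}
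 Let $T$ be a finite set of primes congruent to~$1$ modulo~$l$.
 For $q\in T$, choose $\tau_q\in I_q$ generating the pro-$l$ part of
the tame inertia, and a Frobenius element $\sigma_q\in\Gamma_q$.
 Let $F$ be the free pro-$l$ group on symbols $x_q$, \ $q\in T$.
 By a theorem of Koch~\cite[Section~11.4]{Koch}, the rule
$x_q\mapsto\tau_q$ identifies the Galois group of the maximal
pro-$l$ extension of $\Q$ unramified outside $T$ with the quotient of $F$
by the relations
$$
 y_qx_qy_q^{-1}=x_q^q,\qquad q\in T,
$$
where $y_q\in F$ is any preimage of~$\sigma_q$.

 Let $\pi_p\colon\Gamma\to\Z/l$ be the homomorphism of conductor $p$
with $\pi_p(\tau_p)=1$.
 The \emph{linking matrix} of $T$ has the entry $\pi_p(\sigma_q)$ in
row~$q$ and column~$p$.
 Its rows are the coordinates of the elements $y_q$ in the Frattini
quotient of~$F$.

\Section{Realization of $2$-Groups}

 Let $m\ge4$ be a power of two, and let $\tG\to G$ be a surjection of
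finite groups with the kernel $Z$ of order~$2$.
 Assume that the exponent of $\tG$ divides $m/2$.
 We use the cochains $x$, $y$, $\omega$, $\beta$ of~\ref{twists}.

\begin{thm}
 Let $(\rho,T)$ be an unobstructed Scholz datum for~$G$.
 Then for infinitely many primes $u\notin T$ the homomorphism $\rho$
lifts to an unobstructed Scholz datum $(\trho,T\cup\{u\})$ for~$\tG$
that is ramified at~$u$.
\end{thm}

\begin{proof}
 Let $L$ be the fixed field of $\ker\rho$.
 Each $\psi\in H^1(G)$ is the sum of the characters $\chi_q$ over
a subset $T(\psi)\subset T$.
 Let $a_\psi$ be the product of the primes in $T(\psi)$, so that
$\sqrt{a_\psi}\in L$.
 Put
$$
 M=L(\mu_{2m},\ \sqrt q:q\in T).
$$
 The field $L(\sqrt q:q\in T)$ is unramified at~$2$, hence
\begin{equation}  \label{product}
 \Gal(M/\Q)=G\times E\times(\Z/2m)^*.
\end{equation}
 Here $E$ is the elementary abelian group of all linear functions on
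the span of the $\chi_q$ that vanish on $H^1(G)$.

\medskip\emph{Step 1: Scholz liftings exist.}
 Lemma~\ref{primitives} applied to $\omega$ gives a lifting
$r\colon\Gamma\to\tG$ of $\rho$ that is unramified at all primes
outside~$T$.
 For every place $v$ we choose a lifting $r_v\colon C_v\to\tG$
of~$\rho_v$.
 At a prime $v\notin T$ it is the one induced by~$r$, and $r_\infty$ is
trivial.
 For $q\in T$, take $\tau\in I_q$ with $\lambda_q(\tau)=1$ and put
$r_q(1)=r(\tau)$.
 Then
$$
 r|_{\Gamma_v}=(r_v\lambda_v)^{\nu_v}
$$
for a character $\nu_v$ of~$\Gamma_v$.
 It is zero at the primes outside~$T$.
 For $q\in T$ it vanishes on~$\tau$, so it is unramified; put
$\delta_q=\nu_q(\Fr_q)$.

 Compute $z(\beta)$ using $h=r^*y$ and $\eta_v=r_v^*y$.
 By Lemma~\ref{twists},
$$
 0=z(\beta)=\sum_v\inv_v(\nu_v\nu_v)=\inv_\infty(\nu_\infty\nu_\infty).
$$
 Hence $r$ is trivial on $\Gamma_\infty$.
 Next, for $\psi\in H^1(G)$, compute $z(\psi\omega)$ using
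$h=r^*(\psi x)$ and $\eta_v=r_v^*(\psi x)$:
$$
 0=z(\psi\omega)=\sum_v\inv_v(\psi\nu_v)=\sum_{q\in T(\psi)}\delta_q.
$$
 So the rule $\chi_q\mapsto\delta_q$ defines an element $\gamma_0\in E$.

 Call an odd prime $u\notin T$ \emph{admissible} if its Frobenius in
the group~\eqref{product} is the central element $(1,\gamma_0,1)$.
 Such a prime splits completely in~$L$, is congruent to~$1$ modulo $2m$,
and satisfies $\chi_u(\Fr_q)=\chi_q(\Fr_u)=\delta_q$ for all $q\in T$.
 Put $\trho_u=r^{\chi_u}$.
 This homomorphism is unramified outside $T\cup\{u\}$, trivial on
$\Gamma_\infty$, and equal to $r_q\lambda_q$ on $\Gamma_q$ for $q\in T$.
 On $\Gamma_u$ it is a ramified character with values in~$Z$.
 In particular, $\trho_u$ is surjective.
 Framing $u$ by any lifting of this character, we get a Scholz datum
for~$\tG$.
 Let $z_u$ be its invariant.

 If $\xi$ is inflated from~$G$, then $z_u(\xi)=z(\xi)=0$.
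 Indeed, the same cochains $h$ and $\eta_v$ serve for both data, with
$\eta_u=0$.
 For a cocycle $\xi$ of the form~\eqref{normal-form} one can also take
$\eta_u=0$.
 Therefore $z_u$ induces a linear function on the space $P$
of~\ref{leading}, and this function does not depend on the framing
of~$u$.

\medskip\emph{Step 2: dependence on the prime.}
 For $\psi\in H^1(G)$, define a character $k_\psi$ of
$\Gamma_{L(\sqrt{-1})}$ by
$$
 \gamma\bigl(\sqrt[4]{a_\psi}\bigr)=(-1)^{k_\psi(\gamma)}\sqrt[4]{a_\psi}.
$$
 It is invariant under conjugation by~$\Gamma$.
 Let $\xi=\psi y+\varepsilon x+\theta$ be as in~\eqref{normal-form}, and
let $e$ be a primitive of $\rho^*\varepsilon$ as in
Lemma~\ref{primitives}.
 We claim that for distinct admissible primes $u$ and $u'$
\begin{equation}  \label{variation}
 z_{u'}(\xi)-z_u(\xi)=(k_\psi+e)(\Fr_u)+(k_\psi+e)(\Fr_{u'}).
\end{equation}

 One has $\trho_{u'}=(\trho_u)^\chi$ with $\chi=\chi_u+\chi_{u'}$.
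 The character $\chi$ is trivial on $\Gamma_v$ for all
$v\in T\cup\{\infty\}$.
 Lift it to a homomorphism $X\colon\Gamma\to\Z/4$, the sum of two quartic
Dirichlet characters of conductors $u$ and~$u'$.
 Let $w$ be the corresponding cochain of Lemma~\ref{twists}.
 Then
$$
 \trho_{u'}^*\xi-\trho_u^*\xi=\psi\,dw+(\rho^*\varepsilon)\chi
 =d(\psi w+e\chi).
$$
 So if $h$ is used to compute $z_u(\xi)$, then $h+\psi w+e\chi$ can be
used to compute $z_{u'}(\xi)$.
 We compare the two sums place by place.

 At a prime $v\notin T\cup\{u,u'\}$, the cochain $\psi w+e\chi$ is
inflated from~$C_v$.
 It can be absorbed into~$\eta_v$, so the two terms agree.

 At $v=u$ or $u'$, both homomorphisms take values in~$Z$, so we can take
$\eta_v=0$ for both data.
 On $\Gamma_v$ the character $\psi$ is zero, $e$ is an unramified
character, and $\chi$ is ramified.
 The two terms differ by $\inv_v(e\chi)=e(\Fr_v)$.

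 At $v\in T\cup\{\infty\}$, the two homomorphisms coincide, and we use
the same $\eta_v$ for both.
 Here $\chi=0$ and $2w=X$, and the terms differ by $\inv_v(\psi w)$.
 This is zero at infinity, where $\psi$ is trivial.
 For $q\in T$ the character $w$ is unramified, so the total contribution
is $\sum_{q\in T(\psi)}w(\Fr_q)$.
 Twice this sum is the value of the Dirichlet character $X$ at~$a_\psi$.
 Now $a_\psi$ is a square modulo~$u$, and it is a fourth power exactly
when $k_\psi(\Fr_u)=0$; the same holds for~$u'$.
 So the contribution is $k_\psi(\Fr_u)+k_\psi(\Fr_{u'})$, and
\eqref{variation} follows.

\medskip\emph{Step 3: the symbols are independent.}
 Consider the map
$$
 \Phi\colon H^1(G)\oplus H^2(G)\longrightarrow\Hom(\Gamma_M,\Z/2),
 \qquad(\psi,[\varepsilon])\longmapsto(k_\psi+e)|_{\Gamma_M}.
$$
 It is well defined and linear.
 Indeed, the characters $\chi_q$ and the $1$-cochains inflated from $G$
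vanish on~$\Gamma_M$, and $a_\psi a_{\psi'}/a_{\psi+\psi'}$ is a fourth
power in~$M$.

 Let us show that $\Phi$ is injective.
 Suppose that $\Phi(\psi,[\varepsilon])=0$ and $\psi\ne0$.
 By~\eqref{product}, there is an element $\gamma\in\Gamma$ that fixes
$\sqrt{-1}$ and has $\psi(\gamma)=1$.
 Let $\iota\in\Gamma_\infty$ be the complex conjugation.
 Its image in $\Gal(M/\Q)$ is central, so the commutator $[\iota,\gamma]$
lies in~$\Gamma_M$.
 Since $\iota\in\Gamma_L$, the last assertion of Lemma~\ref{primitives}
gives $e([\iota,\gamma])=0$.
 On the other hand, $\gamma$ multiplies the real fourth root of $a_\psi$
by $\pm\sqrt{-1}$, so the commutator multiplies it by~$-1$.
 Thus $k_\psi([\iota,\gamma])=1$, a contradiction.

 Hence $\psi=0$, and $e$ vanishes on~$\Gamma_M$.
 Then $e$ factors through $\Gal(M/\Q)$, and $\varepsilon$ becomes
a coboundary on this group.
 As $G$ is a direct factor in it, $[\varepsilon]=0$.

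 Now fix an admissible prime~$u$.
 Extend the function induced by $z_u$ on $P$ to a linear function
$\varphi$ on $H^1(G)\oplus H^2(G)$.
 Since $\Phi$ is injective, there is an element $\gamma\in\Gamma_M$ such
that $\Phi(\psi,[\varepsilon])(\gamma)=\varphi(\psi,[\varepsilon])$ for
all pairs.
 Choose a finite Galois extension of $\Q$ containing $M$ through which
all the $k_\psi$ and~$e$ factor.
 By Chebotarev's theorem, there are infinitely many primes $u'$ whose
Frobenius in this extension is conjugate to $\Fr_u\gamma$.
 They are admissible, and \eqref{variation} gives
$$
 z_{u'}(\xi)=z_u(\xi)+\varphi(\psi,[\varepsilon])=0
$$
for every cocycle $\xi$ of the form~\eqref{normal-form}.
 By Lemma~\ref{leading}, the function $z_{u'}$ vanishes on the kernel of
the restriction $H^3(\tG)\to H^3(Z)$, for any framing of~$u'$.

\medskip\emph{Step 4: choice of the framing.}
 This kernel has codimension at most one.
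 If it is a proper subspace, pick a cocycle $\xi$ whose class is
outside it.
 The restriction of $\xi$ to $Z$ is then $t^3$, the only nonzero
normalized $3$-cochain on~$Z$.
 Let $n_0$ and $n_1$ be the two lowest binary digits, viewed as
$1$-cochains on $\Z/m$.
 Then $dn_0=0$ and $dn_1=n_0n_0$, so we can take $\eta_{u'}=n_0n_1$.

 Replace the framing $\lambda$ of $u'$ by $\lambda+2\nu$, where
$\nu\colon\Gamma_{u'}\to\Z/m$ is unramified and surjective.
 This leaves $\lambda^*n_0$ unchanged and adds the reduction $\bar\nu$ of
$\nu$ to $\lambda^*n_1$.
 So $z_{u'}(\xi)$ changes by $\inv_{u'}((\lambda^*n_0)\bar\nu)=1$.
 For one of the two framings, therefore, $z_{u'}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~1]
 Let $G$ be a countably based pro-$2$ group of finite exponent.
 It is the inverse limit of a finite or infinite chain of surjections
$1=G_0\leftarrow G_1\leftarrow\dotsb$ with kernels of order~$2$.
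 Take $m\ge\max(4,2^N)$ divisible by twice the exponent of~$G$.
 The trivial datum for $G_0$ is unobstructed.
 The theorem above lifts it successively to all the groups $G_i$, adding
exactly one ramified prime each time.
 When $G$ has order $2^n$, this proves part~(1).

 In general, we obtain an extension $L/\Q$ with the Galois group~$G$.
 Given a number field $K$, we can choose all the primes among those
unramified in~$K$.
 Then no prime ramifies in $L\cap K$, so $L\cap K=\Q$ and
$\Gal(LK/K)=G$.
 This proves part~(2).
\end{proof}

\begin{rem}
 The argument uses the fact that the kernel $Z$ is cyclic.
 For a larger abelian kernel, the invariant also contains terms
quadratic and cubic in the twist that one Frobenius condition does not
obviously control.
 We do not treat general solvable groups of even order.
\end{rem}

\Section{Realization of $l$-Groups for Odd $l$}

 Let $l$ be odd, and let $G$ be a finite $l$-group with $d$ generators
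and exponent~$m$.
 Let $\bar G$ be a quotient of~$G$.
 We call a surjection $\rho\colon\Gamma\to\bar G$ \emph{good} with
respect to a finite set $T$ of primes congruent to~$1$ modulo~$m$ if it
is unramified outside $T$ and, for some choice of the Frobenius elements
$\sigma_q$,
\begin{itemize}
\item $\rho(\sigma_q)=1$ for all $q\in T$;
\item the linking matrix of $T$ has corank at most~$d$.
\end{itemize}
 Let $\tG$ be a quotient of $G$ lying over $\bar G$.
 Assume that the kernel $A$ of $\tG\to\bar G$ is abelian and contained
in the Frattini subgroup of~$\tG$.
 Then any lifting of $\rho$ to $\tG$ is surjective.

\begin{thm}
 Let $\rho$ be good with respect to~$T$.  Then
\begin{enumerate}
\item $\rho$ has a tamely ramified lifting to $\tG$ that is ramified at
no more than $d$ primes outside~$T$;
\item $\rho$ has a lifting to $\tG$ that is good with respect to a set of
at most $\#T+3d$ primes.
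\end{enumerate}
\end{thm}

\begin{proof}
 Let $L$ be the fixed field of $\ker\rho$, and let $k\le d$ be
the corank of the linking matrix of~$T$.

 Part~(1): apply Lemma~\ref{one-prime} over $\Q$, with $L$ in the role
of~$M$.
 It provides primes that split completely in $L(\mu_m)$ and whose columns
in the linking matrix have any prescribed entries in the rows from~$T$,
up to a nonzero common factor.
 So we can find a set $U$ of $k$ such primes for which the rows indexed by
$T$ in the linking matrix of $T\cup U$ are linearly independent.

 Consider the presentation~\ref{linking} for the set $T\cup U$.
 The elements $y_q$, \ $q\in T$, form a part of a basis of~$F$, so
the quotient of $F$ by their normal closure is a free pro-$l$ group.
 The map $F\to\bar G$ factors through this quotient.
 Hence it lifts to a map $F\to\tG$ that kills all these~$y_q$.
 The relation at $q\in T$ is respected, because $m$ divides $q-1$.
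 For $u\in U$, the elements $x_u$ and $y_u$ are sent into the abelian
group~$A$, and $m$ divides $u-1$.
 So the relation at $u$ is respected too.
 We obtain a lifting $\trho$, unramified outside $T\cup U$, such that
$\trho(\sigma_q)=1$ for $q\in T$.

 Part~(2): we treat the primes $u\in U$ one after another, adding two
primes for each.
 Let $S$ be the union of $T$, \ $U$, and the primes added so far.
 Let $\trho$ be the current lifting, $\widetilde L$ be the fixed field of
its kernel, and $f=\trho(\sigma_u)\in A$.
 Denote by $\fu$ the prime of $L$ determined by~$\Gamma_u$.

 We construct primes $\fv_1$, $\fv_2$,~\dots\ of $L$, together with
homomorphisms $\chi_n\colon\Gamma_L\to\Z/m$.
 The primes $\fv_n$ will lie over distinct rational primes outside $S$
that split completely in $\widetilde L(\mu_m)$.
 Each $\chi_n$ will be unramified outside $\fv_n$ and surjective on
the inertia group at~$\fv_n$.
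 For $1\ne g\in\bar G$, put $s_n(g)=\chi_n(\Fr_{g\fv_n})$.
 We require that
\begin{itemize}
\item[(a)] $\chi_n(\Fr_\fu)=1/2$, and $\chi_n(\Fr_w)=0$ for all
the other primes $w$ over~$S$;
\item[(b)] $\chi_n(\Fr_{g\fv_i})=-s_i(g)$ for $i<n$ and $g\ne1$, and
$\chi_n(\Fr_{\fv_i})=1+\sum_{g\ne1}s_i(g)$;
\item[(c)] $\chi_i(\Fr_{g\fv_n})=-s_i(g)$ for $i<n$ and $g\ne1$.
\end{itemize}
 Condition~(c) prescribes the Frobenius of $\fv_n$ in the cyclic
extensions of $L$ cut out by conjugates of the $\chi_i$.
 Each of them is totally ramified at a prime $g^{-1}\fv_i$ where
the others, and $\widetilde L$, are unramified.
 So the Galois group over $L$ of their compositum with $\widetilde L$ is
a direct product, and Lemma~\ref{one-prime} provides $\fv_n$
and~$\chi_n$.

 The functions $s_n$ belong to a finite set, so $s_i=s_n$ for some $i<n$.
 Put $\chi=\chi_i+\chi_n$.
 Let $v$ and $v'$ be the rational primes below $\fv_i$ and $\fv_n$, and
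choose $\Gamma_v$ and $\Gamma_{v'}$ to be decomposition groups of $\fv_i$
and~$\fv_n$.
 By (b) and~(c), the homomorphism $\chi$ is locally trivial at $g\fv_i$
and $g\fv_n$ for all $g\ne1$.
 It is surjective on the inertia groups at $\fv_i$ and $\fv_n$, so we can
choose $\sigma_v$ and $\sigma_{v'}$ in its kernel.

 Multiply $\trho$ by an $A$-valued cocycle representing the corestriction
of the homomorphism $f^{-\chi}\colon\Gamma_L\to A$.
 By the double coset formula, the result $\trho'$ is unramified outside
$S\cup\{v,v'\}$, and is conjugate to $\trho$ on $\Gamma_p$ for every
$p\in S\setminus\{u\}$.
 On $\Gamma_u$, \ $\Gamma_v$ and $\Gamma_{v'}$ it is equal to
$f^{-\chi}\trho$.
 Hence $\trho'$ kills $\sigma_u$, \ $\sigma_v$ and~$\sigma_{v'}$.
 After all the primes of $U$ are treated, we have a lifting that kills
the chosen Frobenius elements of a set of $\#T+3k$ primes and is
unramified outside this set.

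 It remains to bound the corank.
 In the step just described, let $\pi$ and $\pi'$ be the corestrictions
to $\Gamma$ of $\chi$ and $\chi_n$, reduced modulo~$l$.
 They are linear combinations of $\pi_v$ and $\pi_{v'}$.
 By~(a), both vanish at $\sigma_p$ for $p\in S\setminus\{u\}$.
 By (a) and~(b),
$$
 \pi(\sigma_u)=1,\qquad\pi(\sigma_v)=0,\qquad\pi'(\sigma_v)=1.
$$
 So the columns $v$ and $v'$ vanish in the rows from $S\setminus\{u\}$,
and they meet the rows $u$ and $v$ in an invertible $2\times2$ block.

 Now take a linear relation between the rows indexed by~$T$, by~$U$, and
by the primes of type~$v$.
 If it involves one of the pairs $(u,v)$, the columns $v$ and $v'$ of
the last such pair give a contradiction.
 So it involves only the rows from~$T$, which are independent.
 Thus the rank is at least $\#T+2k$, and the corank is at most $k\le d$.
\end{proof}

\begin{proof}[Proof of Theorem~2]
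 Let $g_1$,~\dots, $g_d$ generate the abelianization of~$G$.
 Using Lemma~\ref{one-prime} over~$\Q$, choose successively primes
$q_1$,~\dots, $q_d$ and homomorphisms $\chi_i\colon\Gamma\to\Z/m$,
unramified outside $q_i$ and surjective on $I_{q_i}$, such that
$\chi_i(\Fr_{q_j})=0$ for $i\ne j$.
 Choose $\sigma_{q_i}$ in the kernel of~$\chi_i$.
 Then $\prod_ig_i^{\chi_i}$ is a good surjection onto the abelianization
with respect to this set of $d$ primes.

 Now lift it along the derived series of~$G$, which takes $\delta-1$
steps.
 Use part~(2) of the theorem above for the first $\delta-2$ steps, and
part~(1) for the last one.
 The total number of primes is at most
$d+3d(\delta-2)+d=(3\delta-4)d$.
\end{proof}

\end{document}
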